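\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1.}\em}{\smallskip}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\AM}{\mathsf{AM}}
\newcommand{\MaxCut}{\textsf{Max-Cut}}
\newcommand{\MaxSAT}{\textsf{Max-2-SAT}}
\newcommand{\OV}{\textsf{OV}}
\newcommand{\ExactIP}{\textsf{Exact-IP}}

\title{Exact Nearest Neighbors and Faster-than-Grover Max-Cut\\ from Communication Protocols}
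\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen and Wang [ITCS 2019] showed that communication protocols yield low-rank decompositions of matrices, and that these decompositions yield fast algorithms. Their algorithms either count approximately or need a whole batch of inputs for a matrix multiplication. We show that protocols also yield \emph{exact data structures}, which answer one query at a time. This has two applications.

\begin{itemize}
\item \textbf{Arthur-Merlin Protocols and Exact Nearest Neighbor Search.} For every $c\ge2$ and every constant $\delta>0$, we preprocess $n$ points in $\{0,1\}^{c\log n}$ in $n^{1+\delta}$ time and then find the \emph{exact} Hamming nearest neighbor of any query in expected time $n^{1-\Omega(1/(c\log^2c))}$, up to polynomial factors in the dimension. The same query counts the points at every distance. With linear space, the query time is $n^{1-1/\poly(c)}$. To our knowledge, no earlier data structure had truly sublinear query time for every constant $c$, even with space $n^{100}$. Our bound matches, online, the offline bound of [Alman and Williams, FOCS 2015].

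\item \textbf{Query Protocols and Quantum Algorithms for Max-Cut.} We solve $\MaxCut$, $\MaxSAT$ and every quadratic Boolean optimization problem with polynomially bounded integer weights in quantum time $2^{0.465n}\poly(n)$, using quantum random access to a classical table. To our knowledge, this is the first worst-case improvement on the exponent $1/2$ of Grover search for these problems.
\end{itemize}
\end{abstract}

\section{Introduction}

Many of the fastest algorithms for high-dimensional search rest on a low-rank decomposition~\cite{AWY15,AW15,ACW16,AW17}. The matrix in question records the answer $F(x,y)$ for every query $x$ and data point $y$. It usually has huge rank, but it agrees in most entries with a matrix of small rank. Chen and Wang~\cite{CW19} observed that communication protocols are a systematic source of such decompositions. They turned quantum protocols into additive sketches for approximate counting, and Arthur-Merlin ($\AM$) protocols into algorithms that find a satisfying pair.

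Neither route answers a single query exactly. A sketch of the data can be queried quickly, but the errors of the decomposition spoil the count. The algorithms that remove these errors split the data into groups so small that most groups contain no error. Such groups are smaller than the rank, so evaluating one group on one query is slower than scanning it. A saving appears only when many queries share one rectangular matrix multiplication.

In this paper we use protocols to obtain decompositions that can be evaluated exactly, one row at a time. We give two connections of this kind. Neither uses fast matrix multiplication.

\subsection{Arthur-Merlin Protocols and Exact Nearest Neighbor Search}

Our first connection combines two ingredients that have counterparts in~\cite{CW19}. We store an additive sketch, and we use an $\AM$ protocol to \emph{locate the entries on which the decomposition is wrong}.

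\begin{theorem}[Informal; see Theorem~\ref{thm:generic}]
Let $M$ be a random matrix of rank $R$. Suppose that Merlin has an accepted $T$-bit proof wherever $M(x,y)\ne F(x,y)$, and that on every input the expected number of accepted proofs is at most $\eps$. Suppose also that Bob's side of the decomposition and of the protocol does not depend on the coins. Then a set $Y$ of $n$ points can be preprocessed so that, given $x$, the sum $\sum_{y\in Y}F(x,y)$ is computed exactly in expected time about $\poly(R,2^T)+\eps n$.
\end{theorem}

\subsubsection{Exact Hamming Nearest Neighbors}

The \emph{best match} problem of Minsky and Papert~\cite{MP69} asks us to store $n$ points of $\{0,1\}^d$ so that the point closest to a query can be found quickly. When $d=c\log n$, one can tabulate all answers in space $n^c$, or scan the data in time about $n$. As~\cite{ACW16} point out, the known data structures stay close to one of these two trivial solutions. The question is whether, for every constant $c$, truly sublinear query time is possible with space a fixed polynomial in $n$. We show that it is, even with linear space.

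\begin{theorem}\label{thm:nn}
Fix a constant $0<\delta\le1/4$. Let $c\ge2$ and $d\le c\log n$. A multiset $Y$ of at most $n$ points in $\{0,1\}^d$ can be preprocessed in time $n^{1+\delta}\poly(c\log n)$ to support the following query: given $x\in\{0,1\}^d$, count the points of $Y$ at each Hamming distance from $x$, and return a point at any requested distance that occurs (in particular, a nearest or a farthest point). Either of the following bounds can be achieved.
\begin{enumerate}
\item The space is $n^{1+\delta}\poly(c\log n)$ and the expected query time is
\[
n^{1-\Omega(1/(c\log^2c))}\cdot\poly(c\log n).
\]
The preprocessing succeeds with probability at least $1-1/n$.
\item The space is $O(cn)$ words and the expected query time is
\[
n^{1-\Omega(1/(c^3\log^3c))}\cdot\poly(c\log n).
\]
The preprocessing is deterministic.
\end{enumerate}
After successful preprocessing, every query is answered correctly, and the expectation is only over coins tossed during that query. A point can be inserted or deleted in time $n^\delta\poly(c\log n)$. The hidden constants depend only on $\delta$.
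\end{theorem}

The queries may therefore be chosen adaptively. The first bound beats a linear scan by a superpolylogarithmic factor for all $d\le(\log n)^{2-\Omega(1)}$.

\paragraph*{Comparison with~\cite{AW15,ACW16}.} Alman and Williams answer a batch of $n$ exact queries in time $n^{2-1/O(c\log^2c)}$. Theorem~\ref{thm:nn} achieves the same time per query with no batch. Alman, Chan and Williams improve the offline bound to $n^{2-1/\widetilde O(\sqrt c)}$. We do not match that dependence on $c$.

\paragraph*{Comparison with~\cite{Cha17,AJW25,GGKS26}.} Truly sublinear query time in dimension $c\log n$ was known for orthogonal range searching, $\ell_\infty$ nearest neighbors, partial match and online Orthogonal Vectors ($\OV$). These data structures use large rectangles on which the answer is constant. Exact Hamming distance has none: if all pairs in $A\times B$ are at the same distance, then $|A||B|\le2^d$~\cite{AEP84}. We use rectangles only to find errors. The bulk of the data is handled by linear algebra.

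\medskip
Standard encodings extend the result to other measures of similarity.

\begin{corollary}\label{cor:other}
The bounds in part~1 of Theorem~\ref{thm:nn} also hold for exact nearest neighbor search and range counting under each of the following measures: Hamming distance with wildcards in the query; inner product and Jaccard similarity on $\{0,1\}^d$; and the $\ell_1$ and $\ell_2$ distances on $\{0,\dots,U\}^d$, for constant $U$.
\end{corollary}

\begin{remark}
The query exponent must tend to $1$ as $c$ grows, unless the $\OV$ conjecture for logarithmic dimension fails. Otherwise, $n$ inner product queries would solve $\OV_{n,c\log n}$ in time $n^{2-\Omega(1)}$ with an exponent independent of $c$.
\end{remark}

\subsection{Query Protocols and a Quantum Algorithm for $\MaxCut$}

Our second connection uses a protocol in which Alice asks Bob a few questions from a moderately large set. Bob can tabulate all his answers in advance, so the protocol is a data structure. We need such a protocol for evaluating a multilinear polynomial.

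\begin{theorem}\label{thm:eval}
Let $Q=32^{2^h}$ for an integer $h\ge0$. Bob holds a multilinear polynomial $P$ over $\F_Q$ in $s$ variables, of degree at most $s/2$, and Alice holds $u\in\F_Q^s$. Alice can compute $P(u)$ by asking for the values of $P$ at no more than $Q\cdot2^{0.1224s}$ points of $\F_{32}^s$. Her computation is a Boolean circuit of size $2^{0.1224s}\poly(s,Q)$, which can be constructed within the same time bound.
\end{theorem}

In matrix terms, each row of the matrix $(\prod_lu_l^{z_l})_{u,z}$ lies in a low-dimensional space spanned by rows from a fixed set of size $32^s$. The important feature is that $0.1224<1/2$. A classical lookup then handles $s$ variables faster than Grover search does, and the lookup can itself be run inside a Grover search over the other variables.

\begin{theorem}\label{thm:maxcut}
Let $f$ be a polynomial of degree at most $2$ with integer coefficients, such that $|f|\le W$ on $\{0,1\}^n$. A bounded-error quantum algorithm finds a maximizer of $f$ on $\{0,1\}^n$ in time
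\[
2^{0.465n}\poly(n,W)\le1.381^n\poly(n,W).
\]
It uses read-only quantum random access to a classical table of that size. In particular, this bound holds for $\MaxCut$ and $\MaxSAT$ with total weight $W$.
\end{theorem}

\paragraph*{Comparison with~\cite{Wil05,Has18,DPCB23}.} Williams's classical algorithm takes time $2^{\omega n/3}\poly(n,W)$, which is slower than Grover search even if $\omega=2$. The short path algorithms of Hastings and of Dalzell, Pancotti, Campbell and Brand\~ao beat Grover search on families of instances, such as random spin glasses. Their guarantees depend on the instance, and they do not give a constant improvement in the exponent on all dense graphs. Theorem~\ref{thm:maxcut} has no assumption on the instance. Unlike those algorithms, it needs exponential memory.

\subsection{Related Works}

\subsubsection{Protocols, Rigidity and Data Structures}

Andoni, Jiang and Weinstein~\cite{AJW25} build data structures from unambiguous $\AM$ protocols under product distributions. Their protocols decide the function itself, while ours certify the errors of a low-rank matrix. A low-rank plus sparse decomposition has long been known to help in computing a linear map~\cite{Val77}, and~\cite{AW17} obtain such decompositions from probabilistic polynomials. What a data structure needs in addition is a fast way to list the sparse part for a query that was not known in advance.

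Our low-rank matrix is an unrolled form of the probabilistic polynomial of~\cite{AW15}, which samples coordinates recursively and interpolates on a short interval. Our first $\AM$ protocol resembles the Goldwasser-Sipser protocol for gap inner product in~\cite{GS89,CW19}, where Merlin names a few coordinates of agreement. Algorithmically it is bit sampling~\cite{IM98}, with false negatives removed by a covering family as in~\cite{Pag16,Ahl17}.

\subsubsection{Polynomial Evaluation}

Theorem~\ref{thm:eval} adapts known ideas to individual degree one. Reducing an evaluation to smaller fields is due to Kedlaya and Umans~\cite{KU11}. Descending to subfields with curves and derivatives is due to Bhargava, Ghosh, Kumar and Mohapatra~\cite{BGKM22}. Answering with derivatives along a line goes back to the private information retrieval protocol of Woodruff and Yekhanin~\cite{WY07}, and reading derivatives from one table of values is used in~\cite{HR25}. Our contribution there is the choice of parameters and its combination with quantum search.

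\subsubsection{Recent Developments in Fine-Grained Complexity}

Alman and Vassilevska Williams~\cite{AV26} refute the 3SUM and APSP hypotheses. They also give a data structure for the entries of a thin matrix product, which needs all rows and columns in advance. Alman, Li, Pant, Pratt and Williams~\cite{ALPPW26} solve Max-$k$-SAT classically in time $(2-\eps_k)^n$.

Preprints of OpenAI and Anthropic announce subexponential algorithms for $k$-SAT; see~\cite{DL26,Maj26} for accounts of them. One of these algorithms also recovers a value from derivatives at cheap points of a curve. They do not affect dense instances of $\MaxSAT$~\cite{Kut26}, and to our knowledge they do not refute the $\OV$ conjecture (see~\cite{Ye26} for recent bounds on $\OV$). We use none of the results in this subsection.

\section{Preliminaries}

Logarithms are in base $2$. We write $[P]$ for the indicator of a statement $P$, $\one_S$ for the indicator vector of a set $S$, and $u^S=\prod_{i\in S}u_i$. Data structures run on a word RAM with $\Theta(\log n)$-bit words. We write $\binom d{\le D}=\sum_{i\le D}\binom di$ and use the standard bound
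\begin{equation}\label{eq:binom}
\binom d{\le pd}\le(e/p)^{pd}\qquad(0<p\le1).
\end{equation}

\subsection{Balanced Random Signs}

\begin{lemma}\label{lem:signs}
Let $k$ be even, and let $\sigma$ be uniform among the vectors in $\{\pm1\}^k$ whose entries sum to zero.
\begin{enumerate}
\item The probability that $\sigma$ takes prescribed values on $\mu$ given coordinates is at most $(k+1)2^{-\mu}$.
\item If $a\in\{-1,0,1\}^k$ has at most $b$ nonzero entries and $\theta>0$, then $\Pr[|\ip a\sigma|>\theta]\le2(k+1)e^{-\theta^2/(2b)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A uniform vector in $\{\pm1\}^k$ sums to zero with probability at least $1/(k+1)$. Conditioning on this event multiplies any probability by at most $k+1$. For a uniform vector, the first probability is $2^{-\mu}$, and the second is bounded by Hoeffding's inequality.
\end{proof}

\subsection{Quantum Search with Table Lookups}

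We use the memory model that is customary for exponential-time quantum algorithms (see, e.g.,~\cite{ABIKPV19}). The algorithm first writes a table $\mathsf{T}$ classically. It may then apply the map $|i\rangle|b\rangle\mapsto|i\rangle|b\oplus\mathsf{T}[i]\rangle$ at a cost polynomial in the lengths of $i$ and $b$. A Boolean circuit with lookup gates can be made reversible with linear overhead, so quantum search takes the following form.

\begin{theorem}[\cite{Gro96,BBHT98}]\label{thm:grover}
Let $G:\{0,1\}^k\to\{0,1\}$ be given by a Boolean circuit of size $C$ with lookup gates, where a lookup gate is charged its cost. A quantum algorithm running in time $2^{k/2}\,C\cdot\poly(k,\log C)$ outputs either a string $y$ with $G(y)=1$ or nothing. If such a string exists, it outputs one with probability at least $2/3$.
\end{theorem}

\section{Data Structures from Arthur-Merlin Protocols}

We first prove the generic connection. We then construct a low-rank matrix for exact inner product, and two protocols for its errors.

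\begin{definition}\label{def:repair}
Let $F:\mathcal X\times\mathcal Y\to\{0,1\}$, where the inputs have $O(d)$ bits. A \emph{repairable decomposition} of $F$ has a set $\Psi$ of proofs, a distribution on coins $r$, and the following two sides.
\begin{itemize}
\item Bob, holding $y$, has a vector $\beta(y)\in\{\pm1\}^R$ and a set $B(y)\subseteq\Psi$ of at most $\lambda$ proofs that he accepts. Neither depends on $r$.
\item Alice, holding $x$ and $r$, has a vector $\alpha_r(x)\in\mathbb Q^R$ and a set $A_r(x)\subseteq\Psi$ of proofs that she accepts.
\end{itemize}
Put $M_r(x,y)=\ip{\alpha_r(x)}{\beta(y)}$. We require two conditions.
\begin{itemize}
\item \emph{Completeness:} for all $r,x,y$, if $M_r(x,y)\ne F(x,y)$ then $A_r(x)\cap B(y)\ne\emptyset$.
\item \emph{Soundness:} for all $x,y$, we have $\mathbb E_r|A_r(x)\cap B(y)|\le\eps$.
\end{itemize}
We call $R$ the \emph{rank}, $\lambda$ the \emph{load} and $\eps$ the \emph{error}. The decomposition has \emph{cost} $C$ if the following hold. Each of $\beta(y)$, $B(y)$, $\alpha_r(x)$ and $A_r(x)$ can be written down in time $C\poly(d)$. Sampling $r$, and computing a single entry $F(x,y)$ or $M_r(x,y)$, take expected time $\poly(d)$. Proofs have $\poly(d)$ bits, and the entries of $\alpha_r(x)$ are $\poly(d)$-bit integers over a common $\poly(d)$-bit denominator.
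\end{definition}

\begin{theorem}\label{thm:generic}
Suppose $F$ has a repairable decomposition with rank $R$, load $\lambda$, error $\eps$ and cost $C$. Then a multiset $Y\subseteq\mathcal Y$ of at most $n$ points can be stored as the points themselves, $R$ counters, and lists of total length at most $\lambda n$, with the following guarantees. An insertion or deletion takes time $C\poly(d,\log n)$. For every $x$, the sum $\sum_{y\in Y}F(x,y)$ is computed without error in expected time $(C+\eps n)\poly(d,\log n)$.
\end{theorem}

\begin{proof}
Treat repeated points as distinct items. Store the sketch $\mathsf{sk}=\sum_{y\in Y}\beta(y)$. For each proof $\psi$, store the list $Y_\psi=\{y\in Y:\psi\in B(y)\}$ if it is nonempty, in a balanced search tree keyed by $\psi$. An update adds or subtracts one vector $\beta(y)$ and changes the lists indexed by $B(y)$.

On query $x$, sample $r$. Concatenate the lists $Y_\psi$ for $\psi\in A_r(x)$, and remove duplicate items to obtain a set $Z$. Output
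\[
\ip{\alpha_r(x)}{\mathsf{sk}}+\sum_{y\in Z}\bigl(F(x,y)-M_r(x,y)\bigr).
\]
The first term equals $\sum_{y\in Y}M_r(x,y)$. By completeness, $F(x,y)=M_r(x,y)$ for all $y\in Y\setminus Z$, so the output is correct.

The total length of the concatenated lists is $\sum_{y\in Y}|A_r(x)\cap B(y)|$. By soundness its expectation is at most $\eps n$. Each entry costs $\poly(d,\log n)$ time, and all other work costs $C\poly(d,\log n)$.
\end{proof}

\subsection{A Low-Rank Matrix for Exact Inner Product}\label{sec:lowrank}

In $\ExactIP_d$, Alice holds $x\in\{\pm1\}^d$ and an integer $t\in[-d,d]$, Bob holds $y\in\{\pm1\}^d$, and the function is $F((x,t),y)=[\ip xy=t]$. The inner product ranges over too many values for low-degree interpolation. We write it as a combination of a few sums, each of which is small with high probability \emph{for every fixed pair} $(x,y)$.

Throughout this subsection and the next, $d$ is a power of two and $m$ is an integer with
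\[
\log d\le m\le d/26.
\]
Put $d_j=d/2^j$, and let $J$ be the least index with $d_J\le4m$. Then $1\le J\le\log d\le m$. Define
\[
m_j=\lceil m2^{-j/2}\rceil,\quad w_j=2m_j\quad(0\le j<J),\qquad w_J=d_J,\qquad R=\binom d{\le26m}.
\]
For $j<J$ we have
\begin{equation}\label{eq:mj}
m_j\le m<\frac{d_j}4,\qquad\frac{m_j^2}{d_j}\ge\frac{m^2}d,\qquad m_j^2\ge\frac{4m^3}d,
\end{equation}
where the last inequality follows from the first two.

\paragraph*{The coins.} Arthur draws a chain $\{1,\dots,d\}=I_0\supset I_1\supset\dots\supset I_J$, where $I_{j+1}$ is a uniformly random half of $I_j$. Thus $|I_j|=d_j$. Define
\[
\sigma_j=\one_{I_j}-2\cdot\one_{I_{j+1}}\quad(j<J),\qquad\sigma_J=\one_{I_J}.
\]
For $j<J$, conditioned on $I_j$, the vector $\sigma_j$ is a uniformly random balanced sign vector on $I_j$ and is zero elsewhere. The sum $\sum_{j=0}^J2^j\sigma_j$ telescopes to the all-ones vector. Hence
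\begin{equation}\label{eq:telescope}
\ip xy=\sum_{j=0}^J2^jE_j,\qquad\text{where }E_j=\sum_{i=1}^d\sigma_j(i)\,x_iy_i.
\end{equation}
We always have $|E_J|\le w_J$. Call the pair $(x,y)$ \emph{wild} for these coins if $|E_j|>w_j$ for some $j<J$.

\begin{lemma}\label{lem:lowrank}
Let $\beta(y)=(y^S)_{|S|\le26m}\in\{\pm1\}^R$. There are vectors $\alpha_r(x,t)$ such that $\ip{\alpha_r(x,t)}{\beta(y)}=[\ip xy=t]$ whenever $(x,y)$ is not wild. The vector $\alpha_r(x,t)$ can be computed in time $R^2\poly(d)$, with the bit lengths required by Definition~\ref{def:repair}. A single value $\ip{\alpha_r(x,t)}{\beta(y)}$ can be computed from $r,x,t,y$ in time $\poly(d)$.
\end{lemma}

\begin{proof}
For an integer $e$ with $|e|\le w_j$, let $L_{j,e}$ be the Lagrange polynomial of degree $2w_j$ that equals $1$ at $e$ and $0$ at the other integers of $[-w_j,w_j]$. Define
\begin{equation}\label{eq:M}
M_r((x,t),y)=\sum_{\substack{|e_0|\le w_0,\ \dots,\ |e_J|\le w_J\\ \sum_j2^je_j=t}}\ \prod_{j=0}^JL_{j,e_j}(E_j).
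\end{equation}
If $(x,y)$ is not wild, the product equals $1$ for $(e_j)_j=(E_j)_j$ and $0$ for every other tuple. So~\eqref{eq:M} equals $[\ip xy=t]$, by~\eqref{eq:telescope}.

Each $E_j$ is linear in $y$. The degree of~\eqref{eq:M} in $y$ is therefore at most
\[
\sum_{j=0}^J2w_j\le8m+4\sum_{j<J}\bigl(m2^{-j/2}+1\bigr)\le8m+14m+4J\le26m.
\]
Reduce modulo $y_i^2=1$, and let $\alpha_r(x,t)$ be the resulting vector of coefficients.

The number of tuples in~\eqref{eq:M} is at most $\prod_j(2w_j+1)\le2^{26m}\le R$, since $26m\le d$. Each term is a product of at most $26m$ affine forms in $y$, and can be expanded in time $R\poly(d)$. All coefficients are $\poly(d)$-bit integers over the denominator $\prod_j(2w_j)!$.

Finally, \eqref{eq:M} is the coefficient of $X^t$ in the Laurent polynomial
\[
\prod_{j=0}^J\ \sum_{|e|\le w_j}L_{j,e}(E_j)\,X^{2^je}.
\]
Since $2^jw_j\le d$ for all $j$, its exponents are at most $(J+1)d$ in absolute value. It can be multiplied out in time $\poly(d)$.
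\end{proof}

\subsection{Two Protocols for Wild Pairs}

It remains to let Merlin prove that a pair is wild. In the first protocol he names a small set of coordinates on which $y$ agrees with $\pm\sigma_j\odot x$, where $\odot$ is the entrywise product. A wild pair has unusually many such sets, so a sparse list of candidates contains one.

\begin{lemma}\label{lem:am1}
$\ExactIP_d$ has a repairable decomposition with rank $R$, load at most $R$, cost $R^2$ and error $\poly(d)\cdot2^{-m^2/d}$. It can be constructed in time $R\poly(d)$, with failure probability at most $2^{-2d}$.
\end{lemma}

\begin{proof}
Let $\eta=\lfloor m^2/d\rfloor$. By~\eqref{eq:mj}, $\eta\le m_j$ for all $j<J$.

\emph{The candidate sets.} For each $j<J$, let $\mathcal T_j$ consist of $3d\cdot2^{m_j-\eta}$ independent uniformly random $m_j$-subsets of $\{1,\dots,d_j\}$. We claim that, with probability at least $1-2^{-2d}$,
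\begin{equation}\label{eq:cover}
\text{for all }j<J,\text{ every }H\subseteq\{1,\dots,d_j\}\text{ with }|H|\ge d_j/2+m_j\text{ contains a member of }\mathcal T_j.
\end{equation}
Write $k=d_j$ and $\mu=m_j$, and fix such a set $H$. A random $\mu$-set lies in $H$ with probability
\[
\prod_{i=0}^{\mu-1}\frac{|H|-i}{k-i}\ge\Bigl(\frac{|H|-\mu}{k-\mu}\Bigr)^\mu\ge2^{-\mu}\Bigl(1-\frac\mu k\Bigr)^{-\mu}\ge2^{-\mu}e^{\mu^2/k}\ge2^{-\mu+\eta}.
\]
So $H$ contains no member of $\mathcal T_j$ with probability at most $e^{-3d}$. A union bound over $j$ and $H$ gives failure probability at most $d\,2^de^{-3d}\le2^{-2d}$. Fix families that satisfy~\eqref{eq:cover}. They are chosen once, before any coins $r$ are tossed.

\emph{The protocol.} Take $\alpha_r$ and $\beta$ from Lemma~\ref{lem:lowrank}. A proof is a pair $(S,p)$ with $S\subseteq\{1,\dots,d\}$, $|S|\le m$ and $p\in\{\pm1\}^S$. Bob accepts it if $y$ equals $p$ on $S$. His load is $\binom d{\le m}\le R$.

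Alice identifies $\{1,\dots,d_j\}$ with $I_j$ in increasing order, so that the members of $\mathcal T_j$ become subsets of $I_j$. For every $j<J$, $S\in\mathcal T_j$ and $\tau\in\{\pm1\}$, she accepts the proof $(S,p)$ with $p_i=\tau\sigma_j(i)x_i$. She accepts no others. There are at most $2^m\poly(d)\le R\poly(d)$ such proofs, so the cost is $R^2$.

\emph{Completeness.} If $M_r\ne F$ at an input, then $(x,y)$ is wild. So $\tau E_j>2m_j$ for some $j<J$ and some sign $\tau$. The set $H=\{i\in I_j:y_i=\tau\sigma_j(i)x_i\}$ has size $(d_j+\tau E_j)/2>d_j/2+m_j$. By~\eqref{eq:cover} it contains some $S\in\mathcal T_j$. Both players accept the corresponding proof.

\emph{Soundness.} Fix $x$, $y$, $j$, $\tau$ and a member of $\mathcal T_j$. Condition on $I_j$, which determines the subset $S\subseteq I_j$. Bob accepts the corresponding proof exactly when $\sigma_j(i)=\tau x_iy_i$ for all $i\in S$. By Lemma~\ref{lem:signs}, this has probability at most $(d+1)2^{-m_j}$. Summing over all choices gives
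\[
\mathbb E_r|A_r(x,t)\cap B(y)|\le\sum_{j<J}2\cdot3d\,2^{m_j-\eta}\cdot(d+1)2^{-m_j}\le\poly(d)\cdot2^{-m^2/d}.\qedhere
\]
\end{proof}

The second protocol has larger error but much smaller load. Merlin reveals one block of Bob's input.

\begin{lemma}\label{lem:am2}
For every power of two $b\le d$, $\ExactIP_d$ has an explicit repairable decomposition with rank $R$, load $d/b$, cost $\max(R^2,2^b)$ and error $\poly(d)\cdot e^{-8m^3b/d^3}$. Its proofs have $O(b+\log d)$ bits.
\end{lemma}

\begin{proof}
Again take $\alpha_r$ and $\beta$ from Lemma~\ref{lem:lowrank}. Split the coordinates into $g=d/b$ fixed blocks of size $b$. A proof is a block $S$ together with a string $p\in\{\pm1\}^S$. Bob accepts it if $y$ equals $p$ on $S$, so his load is $g$. Alice accepts it if
\[
\Bigl|\sum_{i\in S}\sigma_j(i)x_ip_i\Bigr|>\frac{w_j}g\qquad\text{for some }j<J.
\]
She lists her accepted proofs by trying all $g2^b$ of them.

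If $|E_j|>w_j$, then some block contributes more than $w_j/g$ to $E_j$ in absolute value. This proves completeness. For soundness, fix $x$, $y$, a block and an index $j<J$, and condition on $I_j$. By Lemma~\ref{lem:signs} and~\eqref{eq:mj}, the contribution of this block exceeds $w_j/g$ in absolute value with probability at most
\[
2(d+1)\exp\Bigl(-\frac{(2m_j/g)^2}{2b}\Bigr)=2(d+1)\exp\Bigl(-\frac{2m_j^2b}{d^2}\Bigr)\le2(d+1)\exp\Bigl(-\frac{8m^3b}{d^3}\Bigr).
\]
Summing over the $g$ blocks and the $J$ indices proves the lemma.
\end{proof}

\subsection{Exact Nearest Neighbor Search}

\begin{reminder}{Theorem~\ref{thm:nn}}
Exact Hamming distance queries in dimension $c\log n$ take expected time $n^{1-\Omega(1/(c\log^2c))}$ with space $n^{1+\delta}$, or $n^{1-\Omega(1/(c^3\log^3c))}$ with $O(cn)$ words of space. The preprocessing time is $n^{1+\delta}$ and the update time is $n^\delta$. All bounds except $O(cn)$ omit factors $\poly(c\log n)$.
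\end{reminder}

\begin{proof}
If $c>\log n$, or if $n$ is below a constant depending on $\delta$, a linear scan meets the bounds. So assume $c\le\log n$ and that $n$ is large. Pad all points and queries with zeros so that $d$ is a power of two with $c\log n\le d<2c\log n$. Encode bits as signs. The Hamming distance is then $(d-\ip xy)/2$.

\emph{Parameters.} Choose a constant $K\ge13$ with $26(2+\log K)/K\le\delta/2$, and put
\[
m=\Bigl\lfloor\frac{\log n}{K\log c}\Bigr\rfloor.
\]
Then $26m\le2\log n\le d$. Also $m\ge\log d$ for large $n$, because $c\le\log n$. Apply~\eqref{eq:binom} with $pd=26\log n/(K\log c)$. Here $e/p\le cK\log c$, so
\[
\log R\le\frac{26\log n}{K\log c}\cdot\log(cK\log c)\le\frac{26(2+\log K)}K\log n\le\frac\delta2\log n.
\]
For part~1, use Lemma~\ref{lem:am1}. Its construction fails with probability at most $2^{-2d}\le1/n$, and its error is
\[
\eps=n^{-\Omega(1/(c\log^2c))}\poly(d).
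\]
For part~2, use Lemma~\ref{lem:am2}, with $b$ the power of two in $(\frac\delta2\log n,\ \delta\log n]$. Its load is $O(c)$ and its error is
\[
\eps=n^{-\Omega(1/(c^3\log^3c))}\poly(d).
\]
In both cases the cost is at most $n^\delta$.

\emph{The data structure.} Distribute the points among $\lceil\sqrt n\rceil$ groups of capacity $\lceil\sqrt n\rceil$. Store each group by Theorem~\ref{thm:generic}, using the same decomposition for all groups. A new point goes to any group that is not full. The update time is $n^\delta\poly(d)$, and the preprocessing consists of at most $n$ insertions. This also bounds the space in part~1.

In part~2, the points take $O(cn)$ words. The lists have total length $O(cn)$, and each entry and each key takes $O(1)$ words. The counters take $O(R\sqrt n)=O(n)$ words.

\emph{Queries.} Given $x$, query every group with every $t\in[-d,d]$. This gives the number of points of each group at each distance. To return a point at a given distance, scan one group whose count for that distance is positive. The expected time is
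\[
\sqrt n\,(n^\delta+\eps\sqrt n)\poly(d)\le(n^{3/4}+\eps n)\poly(d),
\]
which is within the claimed bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:other}]
For wildcards, repeat every bit of a data point or query twice, and encode a wildcard as $01$. The Hamming distance becomes twice the number of mismatches plus the number of wildcards.

For inner products, replace the zeros of the query $x$ by wildcards. The number of mismatches is then $|x|-\ip xy$. The Jaccard similarity is determined by $\ip xy$, $|x|$ and $|y|$, so we keep one data structure for each value of $|y|$.

For $\ell_1$, write each coordinate in unary. For $\ell_2$, note that for $a,b\in\{0,\dots,U\}$,
\[
ab=\sum_{i=1}^U\sum_{j=1}^U[i\le a]\,[j\le b].
\]
So $\ip xy$ is an inner product of Boolean vectors in dimension $U^2d$. We keep one data structure for each of the $O(d)$ values of $\|y\|_2^2$. In every case the dimension grows by a constant factor, and all the data structures can share one decomposition.
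\end{proof}

\section{Quantum Algorithms from Query Protocols}

\subsection{A Protocol for Multilinear Polynomials}

The protocol repeatedly replaces a point over a field by points over the subfield of index two.

\begin{lemma}\label{lem:descend}
Let $\F_q\subset\F_{q^2}\subseteq\F_Q$, and let $P$ be a multilinear polynomial over $\F_Q$ in $s$ variables, of degree at most $s/2$. Put $N_q=q\binom s{\le s/(2q)}$. For every $u\in\F_{q^2}^s$, the value $P(u)$ can be computed from the values of $P$ at $N_q$ points of $\F_q^s$. A Boolean circuit of size $N_q\poly(s,Q)$, independent of $P$ and $u$, computes these points from $u$ and combines the answers.
\end{lemma}

\begin{proof}
Fix $\xi\in\F_{q^2}\setminus\F_q$, and write $u=a+\xi b$ with $a,b\in\F_q^s$. The polynomial $\varphi(T)=P(a+Tb)$ has degree at most $s/2$, and $\varphi(\xi)=P(u)$. Let $k=\lfloor s/(2q)\rfloor$. Then $q(k+1)>s/2$. By the Chinese remainder theorem, $\varphi$ is determined by its residues modulo $(T-\theta)^{k+1}$ for the $q$ elements $\theta\in\F_q$.

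Fix $\theta$ and put $v=a+\theta b\in\F_q^s$. Since $P$ is multilinear, there are coefficients $\Delta_S$ with
\[
P(v+\zeta)=\sum_{S\subseteq\{1,\dots,s\}}\Delta_S\,\zeta^S
\]
as polynomials in $\zeta$. Substituting $\zeta=(T-\theta)b$ gives
\[
\varphi(T)\equiv\sum_{|S|\le k}\Delta_S\,b^S\,(T-\theta)^{|S|}\pmod{(T-\theta)^{k+1}}.
\]
Substituting $\zeta=\one_S$ gives $P(v+\one_S)=\sum_{S'\subseteq S}\Delta_{S'}$. Hence the values $P(v+\one_S)$ for $|S|\le k$ determine all the coefficients we need, by M\"obius inversion. These points lie in $\F_q^s$, and there are $N_q$ of them over all $\theta$.

The inversion takes $s$ passes. In pass $l$, for each $S\ni l$ with $|S|\le k$, subtract the entry at $S\setminus\{l\}$ from the entry at $S$. The interpolation of $\varphi$ takes $\poly(s,Q)$ operations. The sequence of operations does not depend on $P$ or $u$, so it forms a circuit of the stated size.
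\end{proof}

\begin{reminder}{Theorem~\ref{thm:eval}}
For $Q=32^{2^h}$, a multilinear polynomial of degree at most $s/2$ can be evaluated at any point of $\F_Q^s$ from $Q\cdot2^{0.1224s}$ of its values on $\F_{32}^s$, by a circuit of size $2^{0.1224s}\poly(s,Q)$.
\end{reminder}

\begin{proof}
Let $q_i=32^{2^i}$, so that $\F_{32}=\F_{q_0}\subset\dots\subset\F_{q_h}=\F_Q$. These fields can be constructed in time $\poly(Q)$. Apply Lemma~\ref{lem:descend} recursively, with $q=q_{h-1},\dots,q_0$. Every recursive call evaluates the same polynomial $P$, so the degree bound holds throughout.

We have $\prod_{i<h}q_i<Q$. By~\eqref{eq:binom}, the number of questions is
\[
\prod_{i<h}N_{q_i}\le Q\cdot2^{\gamma s},\qquad\text{where }\gamma=\sum_{i\ge0}\frac{\log(2eq_i)}{2q_i}.
\]
The first three terms of $\gamma$ are less than $0.116293$, $0.006076$ and $0.000011$. The remaining terms sum to less than $10^{-10}$. Thus $\gamma<0.1224$.

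The recursion has $h\le\log Q$ levels, and each level contributes at most $2^{\gamma s}\poly(s,Q)$ gates. The wiring is explicit, so the circuit can be constructed within the same bound.
\end{proof}

\subsection{A Quantum Algorithm for Quadratic Optimization}

\begin{reminder}{Theorem~\ref{thm:maxcut}}
An integer quadratic polynomial $f$ with $|f|\le W$ on $\{0,1\}^n$ can be maximized on $\{0,1\}^n$ in quantum time $2^{0.465n}\poly(n,W)$.
\end{reminder}

\begin{proof}
Let $s=\lfloor0.093n\rfloor$, and split the variables as $(y,z)\in\{0,1\}^{n-s}\times\{0,1\}^s$. Since $f$ is quadratic, on the cube we can write
\[
f(y,z)=f_1(y)+f_2(z)+\sum_{l=1}^sz_l\,g_l(y)
\]
with integer polynomials $f_1,f_2,g_1,\dots,g_s$. Let $(y^*,z^*)$ be a maximizer. We may assume $|z^*|\le s/2$: we also run the algorithm with every $z_l$ replaced by $1-z_l$, and keep the better answer.

Let $Q$ be the least number of the form $32^{2^h}$ with $Q-1>2W$. Then $Q\le\max(32,(2W+1)^2)$. Let $\chi$ generate the multiplicative group of $\F_Q$. The field has characteristic $2$ and $Q-1$ is odd, so for every integer $v$ with $|v|\le2W$,
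\begin{equation}\label{eq:char}
\sum_{a=0}^{Q-2}\chi^{av}=[v=0]\qquad\text{in }\F_Q.
\end{equation}

\emph{The tables.} Draw independent uniform bits $\rho_z\in\F_2$ for $z\in\{0,1\}^s$. For $0\le a\le Q-2$, define
\[
P_a(u)=\sum_{|z|\le s/2}\rho_z\,\chi^{af_2(z)}\prod_{l=1}^su_l^{z_l}.
\]
This polynomial is multilinear and has degree at most $s/2$. Tabulate it classically on all of $\F_{32}^s$. Substituting one variable at a time takes $O(s\cdot32^s)$ field operations. All the tables together take time $32^s\poly(n,W)\le2^{0.465n}\poly(n,W)$.

\emph{The test.} For an integer $t\in[-W,W]$, put
\[
G_t(y)=\sum_{a=0}^{Q-2}\chi^{a(f_1(y)-t)}\,P_a\bigl(\chi^{ag_1(y)},\dots,\chi^{ag_s(y)}\bigr).
\]
Expanding $P_a$ and applying~\eqref{eq:char} gives
\[
G_t(y)=\sum_{|z|\le s/2}\rho_z\,[f(y,z)=t].
\]
Thus $G_t(y)\ne0$ implies that $f(y,z)=t$ for some $z$. For $t^*=f(y^*,z^*)$, the value $G_{t^*}(y^*)$ is a nonempty sum of independent uniform bits, so it is nonzero with probability $1/2$. By Theorem~\ref{thm:eval}, a circuit of size $2^{0.1224s}\poly(n,W)$ with lookup gates computes $G_t(y)$.

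\emph{The search.} For each $t$, use Theorem~\ref{thm:grover} to search for $y$ with $G_t(y)\ne0$. For the largest $t$ that succeeds, try all $2^s$ values of $z$ to find an assignment of value $t$. This returns a maximizer with probability at least $1/3$. Repeating three times and keeping the best assignment raises the probability above $2/3$. Up to factors $\poly(n,W)$, the searches take time
\[
2^{(n-s)/2+0.1224s}=2^{n/2-0.3776s}=O(2^{0.465n}).
\]

Finally, an edge $\{i,j\}$ is cut exactly when $x_i+x_j-2x_ix_j=1$, and the indicator that a $2$-clause is satisfied is also an integer quadratic polynomial. This gives the claims for $\MaxCut$ and $\MaxSAT$.
\end{proof}

\section*{Open Problems and Future Directions}

\begin{itemize}
\item Can exact Hamming queries be answered online in time $n^{1-1/\widetilde O(\sqrt c)}$, matching the offline bound of~\cite{ACW16}?

\item Can online $\OV$ be solved with query time $n^{1-1/O(\log c)}$, matching~\cite{AWY15}? By Theorem~\ref{thm:generic}, it would suffice to find a repairable decomposition of set disjointness with cost $n^{0.1}$ and error $n^{-1/O(\log c)}$.

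\item Is there a worst-case quantum algorithm for dense Max-3-SAT with exponent below $1/2$? Our tables do not extend to it, because the quadratic terms in $z$ would depend on $y$.

\item Can Theorem~\ref{thm:maxcut} be proved for arbitrary weights, or without quantum access to a large memory?
\end{itemize}

\end{document}
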